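\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\newcommand{\B}{\mathbf{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\T}{\mathsf{T}}

\begin{document}
\title{An Anderson transition for the kernels of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a random band matrix on $\Z^d$ with a fixed band width, over $\F_p$ or another field. We prove that its kernel is localized at every band width if $d\le 2$, and delocalized at every large band width if $d\ge 3$. In the second case, the dimension of the delocalized part of the kernel over $\F_p$ obeys the Cohen--Lenstra law, once we condition on the balance between left and right localized vectors.
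\end{abstract}

\section{Introduction}

Let $\F$ be a countable field, $\mathbb R$ or $\mathbb C$, and let $\tau$ be a probability measure on $\F$ with $0<\tau(\{0\})<1$. The basic example is the uniform measure on $\F_p$. Fix positive integers $d$ and $w$, and let $\|\cdot\|$ be the $\ell^1$-norm or the $\ell^\infty$-norm. Let $\B$ be the random matrix indexed by $\Z^d\times\Z^d$ whose entries $\B(x,y)$ with $\|x-y\|\le w$ are i.i.d.\ with law $\tau$, and whose other entries are zero.

We write $\ker\B$ for the space of all $v\in\F^{\Z^d}$ with $\B v=0$, and $\ker_0\B$ for the subspace of finitely supported vectors. We call the kernel \emph{localized} if for every $v\in\ker\B$ and every finite set $S\subset\Z^d$, some vector of $\ker_0\B$ agrees with $v$ on $S$. Otherwise it is \emph{delocalized}. For a space $V$ of vectors, $\supp V$ is the union of the supports of its elements. Let
\[\theta^-=\Prob(0\in\supp\ker_0\B)\qquad\text{and}\qquad\theta^+=\Prob(0\in\supp\ker\B).\]
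By ergodicity, these are the almost sure densities of the two supports.

Our first theorem shows that the behaviour of the kernel changes between dimensions two and three.

\begin{theorem}\label{thmmain}\hfill
\begin{enumerate}[(a)]
\item If $d\le 2$, then for every $w$ the kernel of $\B$ is almost surely localized.
\item If $d\ge 3$, then $\theta^-\to0$ and $\theta^+\to1$ as $w\to\infty$. In particular, for every large enough $w$ the kernel of $\B$ is almost surely delocalized.
\end{enumerate}
\end{theorem}

Both phases occur for $d\ge3$. Indeed, if $\tau(\{0\})>1-(2w+1)^{-d}$, then the nonzero entries form a subcritical percolation, so the kernel is localized. The atom at zero is needed in part (a): if $d=1$ and no entry in the band vanishes, then $\ker_0\B=0$ and $\dim\ker\B=2w$.

M\'esz\'aros \cite{M1} proved that the cokernel of an $n\times n$ Haar-uniform band matrix over $\Z_p$ has the Cohen--Lenstra limiting distribution \cite{CL,FW} exactly when $w-\log_pn\to\infty$. He traced this to localized vectors in the kernel modulo $p$, proposed it as an analogue of the localization/delocalization transition, and asked about $d$-dimensional band matrices and about other entry distributions. Later work treats block bidiagonal matrices \cite{M2}, other patterns of zeros \cite{KLY,JKLY}, and general entries at width $(\log n)^{1+\delta}$ \cite{Raj}. In these models a Cohen--Lenstra limit is obtained only when the number of random entries per row grows. For Haar-uniform entries this is unavoidable \cite{KLY}. We keep $w$ fixed, which is the setting of the Anderson transition proper. Localized vectors then occur with positive density, and the question is what remains after they are factored out.

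\subsection{Band matrices in a box}

Let $\Lambda=\{1,\dots,n\}^d$ and $N=n^d$, and let $\B_n$ be the restriction of $\B$ to $\Lambda\times\Lambda$. If $\tau$ is uniform on $\F_p$, then $\dim\ker\B_n$ has the law of the minimal number of generators of the cokernel of a Haar-uniform $d$-dimensional band matrix over $\Z_p$. The transition can be seen in this single statistic. Below, $Z_1,Z_2$ are independent standard Gaussians, and ``large'' means large in terms of $d$ and $\tau$.

\begin{theorem}\label{thmfluct}
As $n\to\infty$, the variable $N^{-1/2}(\dim\ker\B_n-\E\dim\ker\B_n)$ converges in distribution
\begin{enumerate}[(a)]
\item to $\sigma Z_1$ with $\sigma>0$, if $d\le2$;
\item to the non-Gaussian variable $\sigma_1Z_1+\sigma_2(|Z_2|-\sqrt{2/\pi})$ with $\sigma_2>0$, if $d\ge3$ and $w$ is large.
\end{enumerate}
\end{theorem}

The next theorem explains the second limit. Let $L_n$ be the span of the vectors in $\ker\B_n$ whose support has $\ell^\infty$-diameter at most $n/4$. Define $L_n'$ in the same way for the transpose of $\B_n$. We set
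\[\kappa=\dim L_n\qquad\text{and}\qquad\kappa'=\dim L_n'.\]

\begin{theorem}\label{thmstructure}
Let $d\ge3$ and let $w$ be large. The following hold with probability tending to $1$.
\begin{enumerate}[(a)]
\item $L_n$ is spanned by vectors whose support has diameter at most $\log^5n$.
\item $\dim\ker\B_n=\max(\kappa,\kappa')$.
\item The density of $\supp\ker\B_n$ in $\Lambda$ is $\theta^++o(1)$ if $\kappa'>\kappa$, and $\theta^-+o(1)$ if $\kappa'<\kappa$.
\end{enumerate}
Moreover, $N^{-1/2}(\kappa'-\kappa)$ converges in distribution to $2\sigma_2Z_2$.
\end{theorem}

Thus, with probability close to $1/2$, all kernel vectors are sums of localized ones. In the other case the delocalized part $\ker\B_n/L_n$ has dimension of order $n^{d/2}$, and the support of the kernel covers most of the box.

Part (b) suggests that the rest of the matrix acts like a dense random matrix with $\kappa'-\kappa$ more columns than rows. Over $\F_p$ this is true at the finest scale.

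\begin{theorem}\label{thmCL}
Let $\F=\F_p$ and $d\ge3$, and let $w$ be large and fixed. For all integers $u$ and $k\ge0$,
\begin{equation}\label{CLlaw}
\lim_{n\to\infty}\Prob\big(\dim\ker\B_n=\max(\kappa,\kappa')+k\ \big|\ \kappa'-\kappa=u\big)=p^{-k(k+|u|)}\,\frac{\prod_{j=k+1}^\infty(1-p^{-j})}{\prod_{j=1}^{k+|u|}(1-p^{-j})}.
\end{equation}
\end{theorem}

The right hand side is the classical limit, as $s\to\infty$, of the probability that a uniform $s\times(s+|u|)$ matrix over $\F_p$ has rank $s-k$. For $u=0$, the theorem says that $\dim(\ker\B_n/L_n)$ is distributed in the limit as the rank of a Cohen--Lenstra random group. The limit does not depend on $w$ or $\tau$, although every row has a bounded number of nonzero entries.

\subsection{Comparison with the random field Ising model}

For the Anderson model, one expects localization at any disorder for $d\le2$ and extended states at weak disorder for $d\ge3$. Proofs of the spectral statements for $d\ge2$ were announced in \cite{OA1,OA2}. Theorem~\ref{thmmain} has the same critical dimension, and Theorem~\ref{thmCL} corresponds to Wigner--Dyson statistics in the extended phase.

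The mechanism, however, is that of the random field Ising model. A zero column creates a localized kernel vector, and a zero row creates one for the transpose. In a region of diameter $s$, the imbalance between such defects has order $s^{d/2}$. It competes with a surface term of order $s^{d-1}$, as in the argument of Imry and Ma \cite{IM}. For the Ising model, absence of order for $d\le2$ is due to Aizenman and Wehr \cite{AW}, and order for $d\ge3$ to Imbrie \cite{Imb} and to Bricmont and Kupiainen \cite{BK}. See \cite{ACHP} for a related result on the planar hard-core model.

For $d\le 2$ we follow the strategy of \cite{AW}. For $d\ge3$ we use the idea of Ding and Zhuang \cite{DZ} of flipping the disorder inside a contour, together with the coarse graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}. Our flip transposes a part of the matrix. There is no Hamiltonian, and because of cancellations the rank is not given by a minimal cut. So the surface term has to be extracted from linear algebra, which we do in Lemmas~\ref{lemrows} and~\ref{lemtension}.

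Theorem~\ref{thmstructure}(c) has a mean-field precursor. Coja-Oghlan, Cooley, Kang, Lee and Ravelomanana \cite{CCKLR} proved such a dichotomy for $n\times n$ matrices over $\F_2$ with i.i.d.\ Bernoulli$(c/n)$ entries and $c>e$. See also \cite{GKSS} for the real rank of that model. Zero modes of diluted bipartite lattices in two and three dimensions were studied numerically in \cite{BBID}.

\medskip

\textbf{The structure of the paper:} Section~\ref{secloc} contains a central limit theorem and the results for $d\le2$. The Peierls estimates are developed in Section~\ref{secpeierls}. We use them in Section~\ref{secdeloc} to complete the proofs of Theorems~\ref{thmmain}, \ref{thmfluct} and~\ref{thmstructure}. Theorem~\ref{thmCL} is proved in Section~\ref{secCL}. Section~\ref{secopen} lists some questions that we leave open.

\section{Localization}\label{secloc}

From now on, distances and diameters refer to the $\ell^\infty$-norm. The left kernel of a matrix is the kernel of its transpose. Note that $\B$ and its transpose have the same law. We put $F=\dim\ker\B_n$. For $D\subset\Lambda$, let $K(D)$ and $K'(D)$ be the spaces of vectors supported in $D$ in the kernel and in the left kernel of $\B_n$.

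For a finite set $S$, let $\B^S$ be obtained from $\B$ by replacing the columns in $S$ with zero. Its law is that of $\B$ conditioned on the vanishing of these columns. So for every event $\mathcal E$,
\begin{equation}\label{ac}
\Prob(\B^S\in\mathcal E)\le\tau(\{0\})^{-(2w+1)^d|S|}\,\Prob(\B\in\mathcal E).
\end{equation}
We also have
\begin{equation}\label{pin}
\ker\B^S=\{v\in\ker\B:v|_S=0\}\oplus\F^S,
\end{equation}
and likewise for $\ker_0\B$ and $\ker\B_n$. For a function $f$ of the matrix, let $\nabla_xf=f(\B^{\{x\}})-f(\B)$. For example, $\nabla_xF$ is the indicator of $x\notin\supp\ker\B_n$.

Let $\phi^-_{x,s}$ be the indicator that all vectors of $\ker\B$ supported within distance $s$ of $x$ vanish at $x$. Let $\phi^+_{x,s}$ be the indicator that the unit vector $e_x$ is a linear combination of the rows of $\B$ within distance $s$ of $x$. Then $\phi^+_{x,s}\le\phi^-_{x,s}$, and both are monotone in $s$. Their limits $\phi_x^-$ and $\phi_x^+$ as $s\to\infty$ are the indicators of $x\notin\supp\ker_0\B$ and, by linear duality, of $x\notin\supp\ker\B$. Thus $\E(\phi^-_x-\phi^+_x)=\theta^+-\theta^-$.

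Order $\Z^d$ lexicographically. Let $\mathcal F_x$ and $\mathcal F_{<x}$ be generated by the columns $y\le x$ and $y<x$, respectively, and set
\[Y_x^\pm=\E[\phi_x^\pm\mid\mathcal F_{<x}]-\E[\phi_x^\pm\mid\mathcal F_x].\]
The next lemma is a standard martingale argument, compare \cite{AW,Pen}.

\begin{lemma}\label{lemCLT}
Let $f^-$ and $f^+$ be bounded functions of $\B_n$, depending on $n$, such that
\[\sum_{x\in\Lambda}\E(\nabla_xf^\pm-\phi_x^\pm)^2=o(N).\]
Then $N^{-1/2}(f^--\E f^-,f^+-\E f^+)$ converges in distribution, together with its second moments, to a centered Gaussian vector with the covariance matrix of $(Y_0^-,Y_0^+)$. We have $\Var Y_0^->0$. If $\theta^+>\theta^-$, then also $\Var(Y_0^--Y_0^+)>0$.
\end{lemma}
\begin{proof}
Since $f^\pm(\B^{\{x\}})$ does not depend on column $x$, the Doob decomposition reads
\[f^\pm-\E f^\pm=\sum_{x\in\Lambda}\big(\E[\nabla_xf^\pm\mid\mathcal F_{<x}]-\E[\nabla_xf^\pm\mid\mathcal F_x]\big).\]
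By the orthogonality of martingale differences, this differs from $\sum_{x\in\Lambda}Y_x^\pm$ by $o(\sqrt N)$ in $L^2$. Any linear combination $Y_x$ of $Y_x^-$ and $Y_x^+$ is a bounded martingale difference, and $N^{-1}\sum_{x\in\Lambda}Y_x^2\to\E Y_0^2$ in probability by the ergodic theorem. Under these conditions, the martingale central limit theorem \cite{McL} says that $N^{-1/2}\sum_{x\in\Lambda}Y_x$ converges to a centered Gaussian with variance $\E Y_0^2$.

Let $g$ be $\phi_0^-$ or $\phi_0^--\phi_0^+$. Then $g$ vanishes whenever column $0$ is zero, and this event has positive probability. So if $\E g>0$, then $\E g-\E[g\mid\text{column }0]$ is not almost surely zero. This variable is the conditional expectation of $Y_0^-$, respectively $Y_0^--Y_0^+$, given column $0$. Finally, $\E\phi_0^->0$, since row $0$ is a nonzero multiple of $e_0$ with positive probability.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmmain}(a) and~\ref{thmfluct}(a)]
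Let $\Lambda^\circ$ be the set of sites at distance more than $w$ from $\Z^d\setminus\Lambda$, and let $f^-=\dim K(\Lambda^\circ)$ and $f^+=\dim K'(\Lambda^\circ)$. For $x\in\Lambda^\circ$, the difference $\nabla_xf^-$ is the indicator of $x\notin\supp K(\Lambda^\circ)$. The difference $\nabla_xf^+$ is the indicator that $e_x$ is a combination of the rows in $\Lambda^\circ$. If $x$ is at distance more than $s+w$ from $\Z^d\setminus\Lambda$, then $\nabla_xf^\pm$ lies between $\phi^\pm_{x,s}$ and $\phi_x^\pm$. So Lemma~\ref{lemCLT} applies. By symmetry $\E f^-=\E f^+$, so $N^{-1/2}(f^--f^+)$ converges to a Gaussian with variance $\Var(Y_0^--Y_0^+)$.

Both $f^-$ and $f^+$ lie between $F-|\Lambda\setminus\Lambda^\circ|$ and $F$. Hence $|f^--f^+|=O(n^{d-1})$, which is $O(\sqrt N)$ for $d\le2$. A bounded Gaussian is degenerate, so $\theta^+=\theta^-$. Thus $\supp\ker\B=\supp\ker_0\B$ almost surely. By \eqref{ac}, the same holds for $\B^S$ for all finite $S$.

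Take distinct sites $x_1,\dots,x_j$, and let $S_i=\{x_1,\dots,x_{i-1}\}$. By \eqref{pin}, the projection of $\ker\B$ to these $j$ coordinates has dimension $|\{i:x_i\in\supp\ker\B^{S_i}\}|$. The same formula holds for $\ker_0$. So the two projections are equal, and the kernel is localized.

For $x$ as above, $\phi^+_{x,s}\le\nabla_xF\le\phi^-_{x,s}$. Since $\phi_x^+=\phi_x^-$ almost surely, Lemma~\ref{lemCLT} applies with $f^\pm=F$. This gives Theorem~\ref{thmfluct}(a).
\end{proof}

\section{Peierls estimates}\label{secpeierls}

In the rest of the paper $d\ge3$. Let $\rho<1$ be the largest mass of an atom of $\tau$. Positive constants denoted by $c,C,c_0,C_0,\dots$ depend only on $d$ and $\tau$. We fix a small $\eta>0$. Then $w$ is taken large in terms of $\eta$, and $n$ is taken large in terms of $w$.

\subsection{Cells}

Let $\ell=\lfloor w/(4d)\rfloor$ and $m=\ell^d$. Choose $J$ with $\ell\le n/2^J<2\ell$, and cut $\{1,\dots,n\}$ into $2^J$ intervals at the points $\lfloor in/2^J\rfloor$. The products of these intervals are the \emph{cells}. They are indexed by $I=\{1,\dots,2^J\}^d$, and each has between $m$ and $2^dm$ sites. Distances between cells are measured in $I$, and we identify a set of cells with its union when this causes no confusion. For $i\in I$, let $\hat\imath$ be the union of the cells at distance at most $1$ from $i$. Two properties will be used throughout:
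\begin{itemize}
\item if $x\in i$ and $y\in\hat\imath$, then $\|x-y\|\le w$;
\item if $\|x-y\|\le w$, then the cells of $x$ and $y$ are at distance at most $8d$.
\end{itemize}

Two cells are \emph{adjacent} if their distance is at most $16d$. Connectivity refers to this graph. For $A\subset I$, let $\partial A$ be the set of cells that are adjacent to a cell on the other side of the partition $\{A,I\setminus A\}$. Let $\cA(z,t)$ be the family of those $A$ for which $\partial A$ lies in a connected set of at most $t$ cells containing $z$. A \emph{base} of $A$ is a set $\bar A\in\{\emptyset,I\}$ with $|A\triangle\bar A|\le0.9|I|$. Every $A$ has a base.

\begin{lemma}\label{lemgeom}\hfill
\begin{enumerate}[(a)]
\item If $A$ and $I\setminus A$ are connected, then so is $\partial A$.
\item $|\cA(z,t)|\le e^{Ct}$.
\item If $A\in\cA(z,t)$ has base $\bar A$, then $A\triangle\bar A$ lies within distance $Ct$ of $z$.
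\end{enumerate}
\end{lemma}
\begin{proof}
For (a) we use the argument of Tim\'ar \cite{Tim}. Take a component of $\partial A$, and mark the edges between $A$ and $I\setminus A$ whose endpoints lie in it. Every triangle has an even number of marked edges. Triangles generate the cycle space of our graph, so the same holds for every cycle. Suppose that some edge between $A$ and $I\setminus A$ is not marked. Joining it to a marked edge by a path in $A$ and a path in $I\setminus A$ gives a cycle with one marked edge, a contradiction.

For (b), there are at most $e^{Ct}$ connected sets of size at most $t$ containing $z$. The set $A$ is determined by its intersection with any nonempty set containing $\partial A$.

For (c), let $Q$ be the set of cells within distance $16dt$ of $z$. If the sides of $Q$ are at most $2^J/3$, then $I\setminus Q$ is connected, avoids $\partial A$, and has more than $0.9|I|$ cells. So it is disjoint from $A\triangle\bar A$. Otherwise $2^J\le Ct$, and there is nothing to prove.
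\end{proof}

\subsection{Redundant rows}

The next lemma says that the left kernel is small wherever the kernel does not vanish.

\begin{lemma}\label{lemrows}
Let $M$ be a finite random matrix with independent entries. Let $R_1,\dots,R_s$ be disjoint sets of rows and $S_1,\dots,S_s$ sets of columns, such that the entries in each $R_i\times S_i$ have law $\tau$. Let $\mathcal E$ be the event that for every $i$, some vector of $\ker M$ does not vanish on $S_i$. Let $\beta$ be the dimension of the projection of the left kernel of $M$ to $\bigcup_iR_i$. Then for every $y\ge0$,
\[\Prob(\mathcal E\text{ holds and }\beta\ge y)\le C^s\rho^{y/2}.\]
\end{lemma}
\begin{proof}
Condition on the entries outside $\bigcup_iR_i\times S_i$. Start with the rows outside $\bigcup_iR_i$, and add the rows of $R_1,R_2,\dots$ one at a time. Call a new row redundant if it lies in the span of the earlier ones. Then $\beta$ is the number of redundant rows.

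While the rows of $R_i$ are added, let $W$ be the current kernel. Let $W_i^*$ be the space of functionals on $W$ spanned by the coordinates in $S_i$, and let $a=\dim W_i^*$. The number $a$ never increases, and it stays positive on $\mathcal E$.

Consider the next row as a functional on $W$. Whether it belongs to $W_i^*$ is determined by its entries outside $S_i$. If it does not, it is not redundant. If it does, then either it is redundant, or it decreases $a$ by one. The first alternative has probability at most $\rho^a$, as in \cite{Odl}: choose $a$ coordinates forming a basis of $W^*_i$, and note that given the other entries, only one value of these $a$ entries makes the functional zero.

Let $\lambda=\rho^{-1/2}$ and $g(a)=\prod_{j=1}^a\frac{1-\rho^j}{1-\lambda\rho^j}$. Then $g$ is increasing, $1\le g\le C$, and
\[\rho^a\lambda g(a)+(1-\rho^a)g(a-1)=g(a)\qquad\text{for }a\ge1.\]
So if $\beta_i$ counts the redundant rows of $R_i$ seen so far, then $\lambda^{\beta_i}g(a)1_{a\ge1}$ is a supermartingale. Hence, at the end of $R_i$, the conditional expectation of $\lambda^{\beta_i}1_{a\ge1}$ given the earlier groups is at most $C$. It follows that $\E[\lambda^\beta1_{\mathcal E}]\le C^s$, and Markov's inequality finishes the proof.
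\end{proof}

\subsection{Transposing a part of the matrix}

For $A\subset I$, define $\T_A\B_n(x,y)$ to be $\B_n(y,x)$ if $x,y\in A$, and $\B_n(x,y)$ otherwise. Given $D\subset\Lambda$, let
\[X_A=\dim\{v:\supp v\subset D,\ (\T_A\B_n)v=0\}.\]
Thus $X_\emptyset=\dim K(D)$. If $D=\Lambda$, then $X_\emptyset=X_I=F$.

\begin{lemma}\label{lemchain}
Fix $D$, $z$ and an integer $t\ge1$. With probability at least $1-\exp(-c\eta^2mt^{1/3})$, we have $|X_A-X_{\bar A}|\le\eta mt/4$ for all $A\in\cA(z,t)$ and all bases $\bar A$ of $A$.
\end{lemma}
\begin{proof}
Fix two sets $A,A'$, and let $U$ be the set of sites in $A\triangle A'$. Condition on the entries whose row and column are both outside $U$. Then $\T_A\B_n$ and $\T_{A'}\B_n$ have the same conditional law. In each of them, the remaining entries form $2|U|$ independent groups, each contained in one row or one column. Changing a group changes the rank by at most one. By McDiarmid's inequality,
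\begin{equation}\label{incr}
\Prob(|X_A-X_{A'}|\ge y)\le4\exp\big(-y^2/(4|U|)\big).
\end{equation}

We now coarse grain as in \cite{FFS}. Let $A\in\cA(z,t)$. For $0\le j\le J$, let $A_j$ be the union of the dyadic cubes of side $2^j$ in $I$ in which $A$ has density more than $1/2$. For a box $Q\subset I$, let $e(Q)$ be the number of nearest neighbour pairs in $Q$ separated by $A$, so $e(I)\le2dt$. If the sides of $Q$ are at most $2^{j+1}$, then joining all pairs of cells by coordinatewise paths gives
\[\min(|Q\cap A|,|Q\setminus A|)\le C2^je(Q).\]
Applied to the dyadic cubes, this shows that $|A\triangle A_j|\le C2^jt$. Next apply it to the union of two cubes that share a face and are separated by $A_j$. Each such pair has $e(Q)\ge c2^{j(d-1)}$. So there are at most $t_j=C_0t2^{-j(d-1)}$ such pairs, where $C_0\ge1$, and each of them meets $\partial A$.

These pairs determine $A_j$ up to complementation. To count the possibilities, take a walk of at most $2t$ steps from $z$ that visits all of $\partial A$. List the pairs in the order in which it first meets them, recording for each the cube visited and the direction of the other cube. In units of $2^j$, the displacements between consecutive cubes have total length at most $C(t2^{-j}+t_j)\le Ct2^{-j}$. Put $\alpha=2^{-j(d-2)}$. If $t_j\ge1$, the number of lists is at most
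\[e^{C\alpha t2^{-j}}\sum_{0\le s\le t_j}\Big(2d\sum_{x\in\Z^d}e^{-\alpha\|x\|_1}\Big)^s\le\exp(C(j+1)t_j).\]

Let $j^*$ be the largest $j\le J$ with $t_j\ge1$. Then $A_{\min(j^*+1,J)}$ is $\emptyset$ or $I$, so
\[|A\triangle\bar A|\le9\min(|A|,|I\setminus A|)\le C2^{j^*}t.\]
Redefine $A_{j^*+1}=\bar A$. For each $j\le j^*$, there are at most $\exp(C(j+1)t_j)$ possible pairs $(A_j,A_{j+1})$, and $A_j\triangle A_{j+1}$ has at most $Cm2^jt$ sites. By \eqref{incr}, the probability that $|X_{A_j}-X_{A_{j+1}}|\ge\eta mt/(8(j+1)^2)$ for one of these pairs is at most
\[4\exp\Big(C(j+1)t2^{-j(d-1)}-c\eta^2m\,t2^{-j}(j+1)^{-4}\Big).\]
Since $d\ge3$ and $m$ is large, the second term in the exponent dominates. Since $2^j\le C\sqrt t$, we have $t2^{-j}(j+1)^{-4}\ge ct^{1/3}$. Summing over the at most $C\log(2t)$ values of $j$ proves the lemma.
\end{proof}

\subsection{Surface tension}

Let $V$ be a subspace of $\F^\Lambda$. A cell $i$ is \emph{active} for $V$ if $\hat\imath$ meets $\supp V$. We call $A\subset I$ a \emph{domain} of $V$ if the cells of $\partial A\cap A$ are active and the cells of $\partial A\setminus A$ are not.

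Let $A\subset I$, and let $Y$ be a set of at most one row. Let $E$ be the set of sites in those cells of $A$ that are at distance $1$ from $I\setminus A$. Every cell of $\partial A$ is within distance $16d$ of such a cell, so
\[|E|\ge c_0m|\partial A|.\]
Let $M$ be the submatrix of $\B_n$ with rows $A\setminus Y$ and columns $A\setminus E$. Apply Lemma~\ref{lemrows} to $M$ with the row sets $i\setminus Y$ and the column sets $\hat\imath\cap(A\setminus E)$, where $i\in\partial A\cap A$. Define $\beta(A,Y)=\beta1_{\mathcal E}$ in the notation of that lemma. By Lemma~\ref{lemgeom}(b), for large $m$ we have
\begin{equation}\label{betabound}
\Prob\big(\beta(A,Y)>\eta mt/4\text{ for some }A\in\cA(z,t)\big)\le\rho^{\eta mt/10}.
\end{equation}

The next lemma is deterministic. It shows that transposing a domain enlarges the kernel by an amount proportional to the boundary.

\begin{lemma}\label{lemtension}
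Let $V$ be a space of vectors $v$ supported in $D$ such that $\B_nv$ vanishes outside $Y$. Let $A$ be a domain of $V$ with $A\setminus\partial A\subset D$. Then
\[X_A\ge\dim V+c_0m|\partial A|-\beta(A,Y)-2.\]
\end{lemma}
\begin{proof}
The cells of $\partial A\setminus A$ are inactive, so all vectors of $V$ vanish on these cells and on $E$. Write $v\in V$ as $v_{\rm in}+v_{\rm out}$, by restricting it to $A$ and to its complement. The supports of the two parts lie in cells at distance more than $16d$, so no row meets both. Hence $\B_nv_{\rm in}$ and $\B_nv_{\rm out}$ vanish outside $Y$. Let $V_{\rm in}$ and $V_{\rm out}$ be the spaces of these parts, so that $\dim V\le\dim V_{\rm in}+\dim V_{\rm out}$.

We have $V_{\rm in}\subset\ker M$. As the cells of $\partial A\cap A$ are active, the event $\mathcal E$ holds. The matrix $M$ has at least $|E|-1$ more rows than columns, so its left kernel has dimension at least $\dim V_{\rm in}+|E|-1$. The vectors $u$ in this left kernel that are supported in $A\setminus\partial A$ therefore form a space of dimension at least
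\[\dim V_{\rm in}+|E|-1-\beta(A,Y).\]
Every site within distance $w$ of $\supp u$ in the norm $\|\cdot\|$ lies in $A\setminus E$. So $u$ is in the left kernel of $\B_n$, and the columns of $\T_A\B_n$ indexed by $\supp u$ are the corresponding rows of $\B_n$. Thus $(\T_A\B_n)u=0$.

The operation $\T_A$ does not change the columns outside $A$. So a subspace of $V_{\rm out}$ of codimension at most one is also annihilated by $\T_A\B_n$. The two spaces that we found have disjoint supports contained in $D$, and the lemma follows.
\end{proof}

\section{Delocalization}\label{secdeloc}

\subsection{Droplets}

Let $D_1=\{x\in\Lambda:x_1\le2n/3\}$ and $D_2=\{x\in\Lambda:x_1>n/3\}$. Take $D\in\{D_1,D_2\}$ and a set $Y$ of at most one row. Let $V$ be the space of \emph{all} $v$ supported in $D$ such that $\B_nv$ vanishes outside $Y$.

The cells at distance at least $2$ from all cells meeting $D$ are inactive, and they form a slab containing about a third of $I$. Let $O$ be the component of the set of inactive cells that contains this slab. We call the components of $I\setminus O$ \emph{droplets}. They cover all active cells. Every droplet $A$ is a domain of $V$, has base $\emptyset$, and satisfies $A\setminus\partial A\subset D$. Its complement is connected, so $\partial A$ is connected by Lemma~\ref{lemgeom}(a).

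We have $\dim V\ge X_\emptyset$. So for $\eta<c_0$ and large $m$, Lemma~\ref{lemtension} shows that every droplet $A$ satisfies
\begin{equation}\label{droplet}
X_A-X_\emptyset>\eta mt/2\quad\text{or}\quad\beta(A,Y)>\eta mt/4,\qquad\text{where }t=|\partial A|.
\end{equation}
By Lemma~\ref{lemgeom}(c), the droplet lies within distance $Ct$ of any cell of its boundary. Lemma~\ref{lemchain} and \eqref{betabound} now give, for every cell $i$,
\begin{equation}\label{active}
\Prob(i\text{ is active for }V)\le\varepsilon_w:=\sum_{t\ge1}(Ct)^d\big(e^{-c\eta^2mt^{1/3}}+\rho^{\eta mt/10}\big).
\end{equation}
Here $\varepsilon_w\to0$ as $w\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thmmain}(b)]
Fix $s$, take $n$ large, and let $x$ be a site near the center of $\Lambda$. If $\phi^-_{x,s}=0$, then the cell of $x$ is active for $K(D_1)$. Letting $s\to\infty$, we get $\theta^-\le\varepsilon_w$.

If $\phi^+_{x,s}=1$, then $u\B_n=e_x$ for some $u$ supported in $D_1$, and $u$ is nonzero at a site within distance $w$ of $x$. So for the transposed matrix and $Y=\{x\}$, one of at most $C$ given cells is active. Hence $1-\theta^+\le C\varepsilon_w$.
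\end{proof}

\subsection{Good matrices}

Set
\[r=\lceil\log^4n\rceil,\qquad\Delta=\eta mr,\qquad h=\log^5n.\]
A vector is \emph{small} if its support has diameter at most $h$. A \emph{segment} consists of $r$ consecutive cells in the first coordinate direction. Fix a segment $P_0$, and let $\hat P_0$ be the set of cells at distance at most $1$ from it. We call $\B_n$ \emph{good} if both $\B_n$ and its transpose have the following properties.
\begin{enumerate}[(G1)]
\item $|X_A-X_{\bar A}|\le\eta mt/2$ for all $D\in\{\Lambda,D_1,D_2\}$, $z\in I$, $t\ge r$, $A\in\cA(z,t)$ and bases $\bar A$.
\item $\beta(A,\emptyset)\le\eta mt/4$ for all $z\in I$, $t\ge r$ and $A\in\cA(z,t)$.
\item The projection of the kernel to those cells of $\hat P_0$ that are active for the left kernel has dimension at most $\Delta$.
\end{enumerate}
A quantity is \emph{negligible} if it tends to zero faster than every power of $n$.

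\begin{lemma}\label{lemgood}
There is a constant $c_1>0$ such that, outside an event of negligible probability, $\B_n^S$ is good for all $S\subset\Lambda$ with $|S|\le c_1\Delta/\log n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemchain}, outside an event of negligible probability (G1) holds for $\B_n$ and its transpose with $\eta/4$ in place of $\eta/2$. Replacing a column or a row by zero changes each $X_A$ by at most $2$. So (G1) then holds for all $\B_n^S$ with $|S|\le\Delta/16$, and for their transposes.

For (G2) we use \eqref{betabound}. For (G3) we apply Lemma~\ref{lemrows} to the transpose, with a union bound over the $2^{Cr}$ subsets of $\hat P_0$. Together, (G2) and (G3) fail for $\B_n$ or its transpose with probability at most $\rho^{\Delta/11}$. By \eqref{ac}, the union bound over $S$ costs a factor of at most $\exp((d+1)c_1\Delta)$. It remains to choose $c_1$ small in terms of $d$ and $\rho$.
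\end{proof}

\begin{lemma}\label{lemphase}
Assume that $\B_n$ is good.
\begin{enumerate}[(a)]
\item $L_n$ and $L_n'$ are spanned by small vectors.
\item Let $V\subset\ker\B_n$ be a subspace of codimension at most $20\Delta$ with $V\not\subset L_n$. Then every segment contains at most $C\eta r$ cells that are inactive for $V$.
\item If $F>\kappa'$, then $F-\kappa\le\Delta$. If $F>\kappa$, then $F-\kappa'\le\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{droplet}, (G1) and (G2), every droplet of $K(D_1)$ or $K(D_2)$ has $|\partial A|<r$. So its sites have diameter at most $Cwr\le h$. The restriction of a vector of $K(D_j)$ to one of its droplets is again in the kernel, because different droplets are not adjacent. Since $L_n\subset K(D_1)+K(D_2)$, the statement for $L_n$ follows. The same argument applies to the transpose.

(b) Apply Lemma~\ref{lemtension} with $D=\Lambda$ and $Y=\emptyset$. As $X_{\bar A}=F$, every domain $A\in\cA(z,t)$ of $V$ with $t\ge r$ satisfies
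\begin{equation}\label{short}
c_0m|\partial A|\le F-\dim V+\eta mt\le21\eta mt.
\end{equation}
The restriction of $v\in V$ to a component of the set of active cells is in the kernel. Since $V\not\subset L_n$, some component $\cK$ has diameter at least $2^J/5$.

Let $O$ be a component of $I\setminus\cK$. Then $I\setminus O$ is a domain of $V$, and $\partial O$ is connected by Lemma~\ref{lemgeom}(a). Using \eqref{short} with $t=\max(|\partial O|,r)$ and $\eta$ small, we get $|\partial O|\le C\eta r$. By Lemma~\ref{lemgeom}(c), either $O$ or its complement has diameter at most $C|\partial O|$. The complement contains $\cK$, so it is $O$ that has this property. In particular, $O$ contains no segment.

Given a segment $P$, let $A$ be the complement of the union of those $O$ that meet $P$. This is a domain of $V$. Its boundary is the union of the sets $\partial O$, and each of these meets $P$. So $P\cup\partial A$ is connected, and \eqref{short} with $t=|\partial A|+r$ gives $|\partial A|\le C\eta r$. Every inactive cell of $P$ lies in some $O$, and
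\[|P\cap O|\le C|\partial O|\le C'|O\cap\partial A|.\]
Summing over $O$ proves (b).

(c) Suppose that $F>\kappa'$. Apply (b) to the whole left kernel. Since $\hat P_0$ is covered by $C$ segments, all but $C\eta r$ of its cells are active for the left kernel. Let $V$ be the space of kernel vectors that vanish on these active cells. By (G3), $V$ has codimension at most $\Delta$. For small $\eta$, at least half of the cells of $P_0$ are inactive for $V$. So (b) forces $V\subset L_n$, and hence $F-\kappa\le\Delta$. The second statement follows by transposition.
\end{proof}

Next we describe how $\kappa$ and $\kappa'$ change when some columns are replaced by zero.

\begin{lemma}\label{lemzero}
Let the points of $S\subset\Lambda$ be at distance more than $3h$ from each other, and assume that $\B_n$ and $\B_n^S$ are good. Then $L_n(\B^S)=\{v\in L_n:v|_S=0\}\oplus\F^S$, and
\begin{align*}
\kappa(\B^S)-\kappa(\B)&=|S\setminus\supp L_n|,\\
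\kappa'(\B^S)-\kappa'(\B)&=|\{x\in S:e_x\text{ is a combination of rows of $\B_n$ within distance $2h$ of }x\}|.
\end{align*}
If $S$ is at distance more than $3h$ from $\Z^d\setminus\Lambda$, these two numbers are $\sum_{x\in S}\phi^-_{x,2h}$ and $\sum_{x\in S}\phi^+_{x,2h}$.
\end{lemma}
\begin{proof}
Write $v\in L_n$ as a sum of small kernel vectors. Each term is nonzero at no more than one point of $S$, so we may group the terms by this point. If $v|_S=0$, then the sum of each group vanishes on $S$ and has diameter at most $2h$. Together with \eqref{pin}, this gives the formula for $L_n(\B^S)$. The small vectors also show that $L_n$ projects onto $\F^{S\cap\supp L_n}$, which gives the formula for $\kappa$.

The space $L_n'(\B^S)$ is spanned by small vectors $u$, and for each of them $u\B_n$ is a multiple of a single $e_x$ with $x\in S$. So the image of the map $u\mapsto u\B_n$ on this space is spanned by the vectors $e_x$ counted in the statement. Grouping the terms as before, we see that the kernel of this map is $L_n'(\B)$. The last statement follows from the definitions and Lemma~\ref{lemphase}(a).
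\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmfluct}(b) and~\ref{thmstructure}]
We always have $0\le\kappa,\kappa'\le N$. So by Lemmas~\ref{lemgood} and~\ref{lemzero}, we can apply Lemma~\ref{lemCLT} with $f^-=\kappa$ and $f^+=\kappa'$. The pair $(\kappa,\kappa')$ is exchangeable. Hence
\[N^{-1/2}\big(\kappa+\kappa'-2\E\kappa,\ \kappa'-\kappa\big)\longrightarrow(2\sigma_1Z_1,2\sigma_2Z_2)\]
in distribution, with convergent second moments. By Theorem~\ref{thmmain}(b), $\theta^+>\theta^-$ for large $w$, so $\sigma_2>0$.

For good $\B_n$, Lemma~\ref{lemphase}(c) gives $0\le F-\max(\kappa,\kappa')\le\Delta$. Since $2\max(\kappa,\kappa')=\kappa+\kappa'+|\kappa'-\kappa|$, Theorem~\ref{thmfluct}(b) follows. The limit is not Gaussian, because its third moment is positive.

Theorem~\ref{thmstructure}(a) is Lemma~\ref{lemphase}(a). With probability tending to $1$, we have $|\kappa'-\kappa|>\Delta+1$, and $\B_n$ and all the matrices $\B_n^{\{x\}}$ are good. Then Lemma~\ref{lemphase}(c) gives $F=\max(\kappa,\kappa')$ for all these matrices, which proves (b). On this event, for all $x$ at distance more than $3h$ from $\Z^d\setminus\Lambda$,
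\[1_{x\notin\supp\ker\B_n}=\nabla_xF=\begin{cases}\phi^+_{x,2h}&\text{if }\kappa'>\kappa,\\ \phi^-_{x,2h}&\text{if }\kappa'<\kappa.\end{cases}\]
Since $\E|\phi^\pm_{x,2h}-\phi^\pm_x|\to0$, part (c) follows from the ergodic theorem.
\end{proof}

\section{Cohen--Lenstra statistics}\label{secCL}

In this section $\F=\F_p$, and we prove Theorem~\ref{thmCL}. By symmetry we may assume that $u\ge0$. We write $\iota=\kappa'-\kappa$.

The plan is to replace a few random columns by zero, which hardly changes the law of the matrix. This cuts the delocalized part of the kernel by independent random functionals, and we show that they act like uniform ones. We first check that events of negligible probability can be ignored under the conditioning.

\begin{lemma}\label{lemlower}
We have $\liminf_{n\to\infty}N\,\Prob(\iota=u)>0$.
\end{lemma}
\begin{proof}
Let $\B_n'$ be an independent copy of $\B_n$. Go through the columns one at a time, first replacing the column by zero, and then by the column of $\B_n'$. Each of the resulting $2N+1$ matrices is distributed as $\B_n$ or as some $\B_n^{\{x\}}$. With probability $1-o(1)$ they are all good, and then $\iota$ changes by at most one in each step by Lemma~\ref{lemzero}. By Theorem~\ref{thmstructure}, with probability $1/4+o(1)$ it starts above $u$ and ends below $u$. So one of the matrices has $\iota=u$ with probability at least $c/N$. Now apply \eqref{ac}.
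\end{proof}

Let $\nu=\lceil10\Delta\rceil$. Choose cubes $Q_1,\dots,Q_\nu$ of cells, with side $\lfloor2^J/(3\nu)\rfloor$ in $I$, whose sites are at distance more than $3h$ from the other cubes and from $\Z^d\setminus\Lambda$. In this section $|Q_i|$ denotes the number of sites, so $|Q_i|\ge N^{0.99}$. Let $\delta\in(0,1/4)$ be a small constant, which will be chosen in terms of $d$ and $\tau$ only. We take $\eta$ small in terms of $\delta$.

\begin{lemma}\label{lemfewzeros}
Outside an event of negligible probability, the following holds for all $i$ and all $v\in\ker\B_n$. If the cells of $Q_i$ that are inactive for $\langle v\rangle$ contain at most $\delta|Q_i|/4$ sites, then $v$ has at most $(1/p+\delta)|Q_i|$ zeros in $Q_i$.
\end{lemma}
\begin{proof}
Let $Q=Q_i$. We bound the expected number of counterexamples that are defined on the $w$-neighbourhood of $Q$ and satisfy the equations given by the rows in $Q$. The values outside $Q$ contribute a factor $p^{o(|Q|)}$.

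Choose $\gamma>0$, depending only on $\tau$, such that a cell with $s$ sites carries at most $\rho^{-s/2}$ vectors with fewer than $\gamma m$ nonzero coordinates. Call a cell heavy if $v$ has at least $\gamma m$ nonzero coordinates in it, and light if it is active but not heavy. There are at most $3^{|Q|/m}$ ways to classify the cells as heavy, light or inactive. On inactive cells $v$ is zero.

A row in a light cell annihilates $v$ with probability at most $\rho$. Since $p$ is prime and $\tau$ is not a point mass, the nontrivial Fourier coefficients of $\tau$ have modulus at most $1-c$. So a row in a heavy cell annihilates $v$ with probability at most $1/p+e^{-c\gamma m}$. All $s$ rows of such a cell do so with probability at most $2p^{-s}$.

Fix the classification, and let $n_1$ be the number of sites in light cells. The expected number of counterexamples is at most $p^{o(|Q|)}2^{|Q|/m}\rho^{n_1/2}\pi$, where $\pi$ is the probability that a uniform vector on the heavy cells has at least $(1/p+3\delta/4)|Q|-n_1$ zeros. Either $n_1\ge\delta|Q|/4$, or $\pi\le e^{-\delta^2|Q|/2}$ by Hoeffding's inequality. In both cases the total is exponentially small in $|Q|$ if $m$ is large.
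\end{proof}

Let $U=\{x:\phi^-_{x,2h}=1\text{ and }\phi^+_{x,2h}=0\}$. We call $\B_n$ \emph{typical} if the conclusions of Lemmas~\ref{lemgood} and~\ref{lemfewzeros} hold and, for every $i$,
\begin{itemize}
\item $|U\cap Q_i|\ge(1-\delta)|Q_i|$;
\item the cells of $Q_i$ that are active for the span of the small kernel vectors contain at most $\delta|Q_i|/8$ sites.
\end{itemize}
We have $\Prob(x\in U)\ge\theta^+-\theta^-$. By \eqref{active}, a given cell is active in the above sense with probability at most $\varepsilon_w$. Both events depend only on the columns within distance $3h$. So for large $w$, McDiarmid's inequality shows that $\B_n$ is typical outside an event of negligible probability.

Let $W=\ker\B_n/L_n$. If $\B_n$ is good and $x\in U\cap Q_i$, then $x\notin\supp L_n$, so $v\mapsto v(x)$ is a well-defined functional on $W$.

\begin{lemma}\label{lemuniform}
Fix a typical $\B_n$ and a set $\cJ\subset\{1,\dots,\nu\}$ with $|\cJ|\ge\nu/2$ and $\dim W=|\cJ|+u$. For $i\in\cJ$, let $x_i$ be independent and uniform on $U\cap Q_i$. Then
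\[\Prob\big(\dim\{v\in W:v(x_i)=0\text{ for all }i\in\cJ\}=u+k\big)\]
converges to the right hand side of \eqref{CLlaw}, uniformly in $\B_n$ and $\cJ$.
\end{lemma}
\begin{proof}
Note that $5\Delta\le\dim W\le11\Delta$. We begin with a rough bound that holds for every vector.

\begin{claim}\label{clall}
For all nonzero $v\in W$ and all $i\in\cJ$, we have $\Prob(v(x_i)=0)\le p^{-1}e^{C\delta}$.
\end{claim}
\begin{proof}
Lift $v$ to the kernel, and apply Lemma~\ref{lemphase}(b) to $L_n+\langle v\rangle$. All but a $o(1)$ fraction of $Q_i$ can be tiled by segments. So for small $\eta$, the cells of $Q_i$ that are inactive for this space contain at most $\delta|Q_i|/8$ sites. A cell that is active for $L_n+\langle v\rangle$ but not for $L_n$ is active for $\langle v\rangle$. Hence Lemma~\ref{lemfewzeros} applies to $v$, and the probability is at most $(1/p+\delta)/(1-\delta)$.
\end{proof}

Call a nonzero $v\in W$ \emph{biased} if $|\Prob(v(x_i)=0)-1/p|>N^{-0.1}$ for some $i\in\cJ$.

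\begin{claim}\label{clmost}
At most $e^{-c_2\Delta}|W|$ vectors are biased, where $c_2>0$ depends only on $d$ and $\tau$.
\end{claim}
\begin{proof}
Fix $i$, let $f(v)=\E\exp(2\pi\sqrt{-1}\,v(x_i)/p)$, and let $j=\lfloor c_1\Delta/(2\log n)\rfloor$. Let $y_1,\dots,y_{2j}$ be independent copies of $x_i$, and let
\[\psi=e_{y_1}+\dots+e_{y_j}-e_{y_{j+1}}-\dots-e_{y_{2j}}.\]
By the orthogonality of characters, the average of $|f|^{2j}$ over $W$ is the probability that $\psi$ annihilates $\ker\B_n$. This is the probability that $\psi=\xi\B_n$ for some vector $\xi$.

Suppose that this happens, and let $S=\{y_1,\dots,y_{2j}\}$. Then $\xi$ is in the left kernel of the good matrix $\B_n^S$. By \eqref{pin}, we have $F(\B^S)\ge F(\B)$ and $\kappa(\B^S)\le\kappa(\B)+|S|$. So $F(\B^S)-\kappa(\B^S)\ge5\Delta-|S|>\Delta$. By parts (c) and (a) of Lemma~\ref{lemphase}, the left kernel of $\B_n^S$ is spanned by small vectors.

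Suppose that some $y_s$ is at distance more than $3h$ from the other $2j-1$ points. Then $\psi(y_s)\ne0$, so one of these small vectors is mapped by $\B_n$ to a nonzero multiple of $e_{y_s}$. This contradicts $y_s\in U$. Thus every point has another point within distance $3h$. The resulting graph on the $2j$ indices has a spanning forest with at least $j$ edges. A union bound over the forests gives
\[\frac1{|W|}\sum_{v\in W}|f(v)|^{2j}\le(2j+1)^{2j}\Big(\frac{Ch^d}{|Q_i|}\Big)^j\le N^{-0.9j}.\]
So $|f(v)|>N^{-0.1}$ for at most $N^{-0.7j}|W|$ vectors. Since $\Prob(v(x_i)=0)=p^{-1}\sum_{a\in\F_p}f(av)$, at most $p\nu N^{-0.7j}|W|$ vectors are biased. The claim follows from the choice of $j$.
\end{proof}

We now fix $\delta$ so that the factor in Claim~\ref{clall} satisfies $e^{C\delta\nu}\le e^{c_2\Delta/2}$. This is legitimate, because $c_2$ does not depend on $\delta$, $\eta$ or $w$.

Let $s=\lfloor\log\log n\rfloor$, and let $W'$ be the common kernel of the first $|\cJ|-s$ functionals. By the two claims, the expected number of biased vectors in $W'$ is at most $p^{u+s}e^{-c_2\Delta/2}=o(1)$. Every other nonzero vector lies in $W'$ with probability $(1+o(1))p^{s-|\cJ|}$. Hence $\E|W'|\le(1+o(1))p^{u+s}$, while always $|W'|\ge p^{u+s}$. So with probability $1-o(1)$, the space $W'$ has dimension $u+s$ and contains no biased vector.

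Let $W''$ be a $g$-dimensional space without biased vectors, and let $\pi$ be the probability that $v\mapsto v(x_i)$ vanishes on $W''$. Computing the expected size of its kernel in $W''$ in two ways, we get
\[p^{g-1}+\pi(p^g-p^{g-1})=1+(p^g-1)\big(p^{-1}+O(N^{-0.1})\big).\]
So $\pi=p^{-g}+O(N^{-0.1})$, whereas a uniform functional would give $p^{-g}$. Therefore, up to an error $O(sN^{-0.1})$ in total variation, the dimension left after the last $s$ functionals is distributed as the dimension of the kernel of a uniform $s\times(s+u)$ matrix. Since $s\to\infty$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCL}]
Choose $x_i\in Q_i$ uniformly and independently of each other and of $\B$, and let $S=\{x_1,\dots,x_\nu\}$. Let $p_0>0$ be the probability that a given column of $\B$ is zero. The law of $\B_n^S$ has density
\[\prod_{i=1}^\nu\frac{\text{number of zero columns in }Q_i}{p_0|Q_i|}\]
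with respect to the law of $\B_n$. This density is at most $p_0^{-\nu}$. By Hoeffding's inequality, it is $1+O(\nu N^{-1/3})$ outside an event of probability at most $\exp(-N^{1/4})$. So the two laws give every event the same probability, up to a factor $1+o(1)$ and a negligible additive error. In view of Lemma~\ref{lemlower}, it is enough to prove \eqref{CLlaw} for $\B_n^S$.

Let $\cJ=\{i:x_i\in U\}$. Outside an event of negligible probability, $\B_n$ is typical, $\B_n^S$ is good, and $|\cJ|\ge\nu/2$. Then Lemma~\ref{lemzero} gives
\[\iota(\B^S)=\iota(\B)-|\cJ|.\]
If $i\notin\cJ$, there are two possibilities. Either all kernel vectors vanish at $x_i$, or their value at $x_i$ can be changed freely by a small kernel vector, which vanishes on the rest of $S$. So by \eqref{pin} and Lemma~\ref{lemzero},
\[F(\B^S)-\kappa(\B^S)=\dim\{v\in W:v(x_i)=0\text{ for all }i\in\cJ\}.\]

Condition on a typical $\B_n$ and on a set $\cJ$ with $|\cJ|\ge\nu/2$ and $\iota(\B)-|\cJ|=u$. Then $\iota(\B)>\Delta$, so $F=\kappa'$ by Lemma~\ref{lemphase}(c), and $\dim W=|\cJ|+u$. The points $x_i$ with $i\in\cJ$ are conditionally independent and uniform on $U\cap Q_i$, so Lemma~\ref{lemuniform} applies. Writing $\pi_u(k)$ for the right hand side of \eqref{CLlaw} and averaging, we obtain
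\[\Prob\big(\iota(\B^S)=u,\ F(\B^S)-\kappa(\B^S)=u+k\big)=(\pi_u(k)+o(1))\,\Prob\big(\iota(\B^S)=u\big)\]
up to a negligible error. When $\iota=u\ge0$, we have $\max(\kappa,\kappa')=\kappa+u$. The theorem follows.
\end{proof}

\section{Open problems}\label{secopen}

\subsection{The localization length in the plane}

Theorem~\ref{thmmain}(a) gives no rate. For the planar random field Ising model, the influence of the boundary decays exponentially \cite{DX,AHP}.

\begin{problem}
Let $d=2$. Is $\ker\B_n$ spanned by vectors of diameter $O(\log n)$, with probability tending to $1$?
\end{problem}

\subsection{The whole cokernel}

For a band matrix over $\Z_p$, our results describe the rank of the cokernel but not its isomorphism type.

\begin{problem}
For $d\ge3$ and large fixed $w$, extend Theorems~\ref{thmstructure} and~\ref{thmCL} to matrices over $\Z/p^j\Z$.
\end{problem}

\subsection{Symmetric matrices}

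A symmetric matrix has $\kappa=\kappa'$, so the imbalance that destroys delocalization in the plane is absent.

\begin{problem}
Is the kernel of a symmetric band matrix with large fixed $w$ delocalized already for $d=2$? Does $\dim(\ker\B_n/L_n)$ then have the same limit as the corank of a uniform symmetric matrix, without any conditioning?
\end{problem}

\end{document}
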